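\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{The}{Theorem}[section]
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Lem}[The]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\dv}{div}
\newcommand\cS{\mathcal S}
\newcommand\cZ{\mathcal Z}
\newcommand\cL{\mathcal L}
\newcommand\cP{\mathcal P}
\newcommand\cQ{\mathcal Q}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cO{\mathcal O}
\newcommand\fp{\mathfrak p}
\newcommand\fq{\mathfrak q}
\newcommand\CC{\mathbb C}
\newcommand\QQ{\mathbb Q}
\newcommand\Eis{\mathbf E}
\newcommand\vir{\mathrm{vir}}

\begin{document}
\title{Special cycles on unitary Shimura varieties of arbitrary signature and derivatives of Eisenstein series}
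\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an arithmetic Siegel--Weil formula for compact unitary Shimura varieties of arbitrary signature, with any number of indefinite places. It identifies the heights of the virtual special cycles $\cZ(t)$, $t\neq0$, with the Fourier coefficients of the derivative of a Hilbert Eisenstein series. The identity is proved place by place, at all archimedean places and at all odd unramified primes. The hermitian lattice is arbitrary, so bad reduction is allowed.
\end{abstract}

\section*{Introduction}

Let $F$ be a CM field with maximal totally real subfield $F_0$, let $\eta$ be the quadratic character of $F/F_0$, and put $N=2|\mathrm{disc}\,F|$. Fix a CM type $\Phi$ and a hermitian space $V$ over $F$ of dimension $n$, with signature $(r_\tau,r_{\bar\tau})$ at $\tau\in\Phi$. After scaling the form and changing $\Phi$ we may assume that $r_\tau\geq1$ for all $\tau\in\Phi$. We suppose that $V$ is definite at some archimedean place, which makes the Shimura variety compact. We fix $\tau_0\in\Phi$ at which $V$ is indefinite and write $r=r_{\tau_0}$. There is no other condition on the signatures.

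Let $\Lambda\subset V$ be any integral $O_F$-lattice, and let $A_0$ be a polarized abelian variety with complex multiplication by $O_F$ of type $\Phi$. Over a sufficiently large number field $E\subset\CC$, the Shimura variety $S$ of $\mathrm U(V)$ carries a polarized abelian scheme $A$ with $O_F$-action attached to $\Lambda$. Let $\cS$ be any flat projective model of $S$ over $O_E[1/N]$ to which these data extend. (Section 2 contains the details.) For each embedding $\tau:F\to E$ we have a vector bundle of rank $r_\tau$,
\[
\cL_\tau=\Hom\bigl(H_1^{\rm dR}(A_0)_\tau,\Lie(A)_\tau\bigr).
\]
We put $\cP=\cL_{\tau_0}$ and $\cQ=\bigoplus_{\tau\notin\Phi}\cL_\tau$, and we let $m$ be the rank of $\cQ$.

For $t\in F_0^\times$, the \emph{special cycle} $\cZ(t)\to\cS$ of Kudla and Rapoport \cite{KR} parametrizes $O_F$-linear homomorphisms $x:A_0\to A$ of hermitian norm $t$. Its generic fibre has codimension $m$, but it can have vertical components of much larger dimension. It carries a virtual class $[\cZ(t)]^\vir$ of codimension $m$ with obstruction bundle $\cQ$, compare \cite{Ma}.

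We determine the height of this class with respect to $\hat c_r(\cP)\hat\alpha$. Here $\alpha$ is any polynomial in the Chern classes of the $\cL_\tau$ with rational coefficients, homogeneous of degree $\dim S-m-r+1$. The result depends on $\alpha$ only through the Chern number
\[
\kappa=(-1)^m\deg\bigl(\alpha\,c_{r-1}(\cP)\,c_m(\cQ)\cap[S]\bigr),
\]
which is nonzero for suitable $\alpha$.

The $\tau_0$-component of $\Lie(x)$ is a section $dx$ of $\cP$ on $\cZ(t)$. It has no zero in characteristic $0$. Hence its localized top Chern class $(dx)^![\cZ(t)]^\vir$ is supported in finite characteristics, and we first describe this class. Let $\fq\nmid N$ be a prime of $E$ of residue characteristic $p$, and let $O$ be the completed strict henselization of $O_E$ at $\fq$. Let $\fp$ be the prime of $F_0$ below $\tau_0^{-1}(\fq)$, with norm $q$ and uniformizer $\varpi$. For $j\geq1$ put $\tau_j=\bar\tau_0$ if $\fp$ is inert in $F$ and $j$ is odd, and $\tau_j=\tau_0$ otherwise.

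\begin{The}\label{A}
There are abelian schemes $A_j$ over $O$ of CM type $(\Phi\setminus\{\tau_0\})\cup\{\tau_j\}$, and isogenies $A_0\to A_j$ of degree $q^j$ defined modulo $p$, with the following property. If $\cZ_j(t)$ is the special cycle formed with $A_j$ in place of $A_0$, then
\[
(dx)^![\cZ(t)]^\vir=\sum_{j\geq1}c_{r_{\tau_j}-1}(\cL_{\tau_j})\cap\bigl(\dv(p)\cdot[\cZ_j(t)]^\vir\bigr)
\]
in the Chow group of the special fibre of $\cZ(t)_O$. The sum is finite.
\end{The}

The point of the proof is that, modulo $p$, the condition $dx=0$ forces $x$ to factor through a fixed isogeny. The zero scheme of $dx$ thereby acquires a second description inside another special cycle, where one of its equations is divisible by $p$. We split off this factor and repeat. The vertical components of $\cZ(t)$ never have to be determined.

Next we take degrees. Let $\Int_\fq(t)$ be the degree, over the residue field of $\fq$, of the part of $\alpha\cap(dx)^![\cZ(t)]^\vir$ lying above $\fq$. For a finite place $v$ of $F_0$ let $\delta_v(t)$ be the density of representations of $t$ by $\Lambda_v$, normalized as in Section 4. For a real place put $\delta_v(t)=(2\pi)^n(t_v)_+^{n-1}/\Gamma(n)$, where $a_+=\max(a,0)$. Write $\delta^v(t)=\prod_{w\neq v}\delta_w(t)$.

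\begin{The}\label{B}
Let $z_\fp=\eta(\fp)^nq^{1-n}$. Then
\[
\Int_\fq(t)=\ord_\fq(p)\,\kappa\,\delta^\fp(t)\sum_{j\geq1}z_\fp^{\,j}\,\delta_\fp(t\varpi^{-j}).
\]
If $\Lambda_\fp$ is self-dual, the sum equals $(1-z_\fp/q)\sum_{j=0}^{\ord_\fp t}jz_\fp^{\,j}$.
\end{The}

For an embedding $\sigma:E\to\CC$, let $v(\sigma)$ be the real place of $F_0$ below $\sigma\tau_0$. A vector $y=(y_v)_{v\mid\infty}$ of positive numbers determines a Green form $\mathfrak g(t,y)$ of Kudla's type for the special cycle on $S_\sigma(\CC)$. The archimedean counterpart of Theorem \ref{B} is the following.

\begin{The}\label{C}
With $v=v(\sigma)$ we have
\[
\int_{S_\sigma(\CC)}\mathfrak g(t,y)\wedge c_r(\cP)\,\alpha
=-\kappa\,\delta^v(t)\,\frac{(2\pi)^n}{\Gamma(n)}\int_0^\infty\bigl((t_v+\xi)_+^{n-1}-(t_v)_+^{n-1}\bigr)e^{-4\pi y_v\xi}\,\frac{d\xi}{\xi}.
\]
\end{The}

Finally we compare with an Eisenstein series. Put $\widehat\cZ(t,y)=([\cZ(t)]^\vir,\mathfrak g(t,y))$. Let
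\[
\Eis(\zeta,u)=\sum_{t\in F_0}\Eis_t(y,u)\,e^{2\pi i\tr(t\zeta)},\qquad y=\operatorname{Im}\zeta,
\]
be the Hilbert Eisenstein series of parallel weight $n$ attached to $\Lambda$, normalized as in Section 6. Its Siegel--Weil point is $u=0$. Arithmetic degrees over $O_E[1/N]$ are defined modulo $\sum_{p\mid N}\QQ\log p$.

\begin{The}\label{D}
For every $t\in F_0^\times$,
\[
\widehat\deg\bigl(\widehat\cZ(t,y)\cdot\hat c_r(\cP)\,\hat\alpha\bigr)\equiv-\frac{[E:F_0]}{2}\,\kappa\,\frac{\partial}{\partial u}\Eis_t(y,u)\Big|_{u=0}\quad\bmod\ \sum_{p\mid N}\QQ\log p .
\]
More precisely, the contributions of each place $v\nmid N$ of $F_0$ to the two sides are equal as real numbers.
\end{The}

Identities of this kind were proposed by Kudla \cite{Ku}. As far as we know, the cases proved so far over number fields all have a single indefinite place, of orthogonal signature $(n,2)$ or unitary signature $(n-1,1)$, so that $\cZ(t)$ is a divisor. Closest to Theorem \ref{D} are the formula of Kudla, Rapoport and Yang for Shimura curves \cite{KRY}, and the results of Bruinier and Howard \cite{BH} and of Guo \cite{Gu} on heights of special divisors in signature $(n-1,1)$. For cycles of higher rank in that signature see \cite{LZ}, \cite{Ch}. In arbitrary signature, Madapusi \cite{Ma} constructed the cycle classes at primes of good reduction. Garcia and Sankaran \cite{GS} and Funke and Hofmann \cite{FH} constructed Green forms for $\mathrm U(r,s)$, but the archimedean heights are computed in \cite{GS} only for $s=1$. Theorem \ref{D} establishes the formula for the nonconstant coefficients in genus one without these restrictions on the signature. We do not treat the constant term, the primes dividing $N$, noncompact varieties, or cycles of higher rank.

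Two techniques in Section 3 have precedents. Terstiege \cite{Te} compares, on the Drinfeld half plane, the cycles attached to an endomorphism and to its product with a quaternionic uniformizer, first by Dieudonn\'e modules and then by Grothendieck--Messing theory. We prove Proposition \ref{key} in the same two stages. Isogenies in characteristic $p$ which change the signature are used by Helm \cite{He} and by Tian and Xiao \cite{TX}.

There are six sections. Section 1 contains two lemmas from intersection theory, and Section 2 defines the cycles. Theorem \ref{A} is proved in Section 3. Section 4 treats the complex fibres and proves Theorem \ref{C}. Theorems \ref{B} and \ref{D} are proved in Sections 5 and 6.

\section{Virtual classes and localized Chern classes}

Let $X$ be a flat projective scheme of pure relative dimension $d$ over $O_E[1/N]$ or over $O$. Chow groups are graded by relative dimension, as in \cite[Ch.~20]{Fu}. If $s$ is a section of a vector bundle, $s^!$ denotes the localized top Chern class. It takes values in the Chow group of the zero scheme of $s$, see \cite[\S14.1]{Fu}.

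A finite unramified morphism $Z\to X$ is \'etale locally a closed immersion. It therefore has a conormal sheaf and a normal cone \cite[\S1]{Vi}. Let $s(Z,X)$ be the Segre class of this cone. We call a vector bundle $\cE$ on $X$ an \emph{obstruction bundle} for $Z$ if the conormal sheaf is a quotient of $\cE^\vee|_Z$. In that case we put
\begin{equation}\label{vir}
[Z]^\vir=\{c(\cE)\cap s(Z,X)\}_{d-\operatorname{rk}\cE}.
\end{equation}
This is the intersection of the normal cone with the zero section of $\cE$, so it is the usual virtual class.

\begin{Lem}\label{segre}
Let $\cF$ be a vector bundle on $X$, and let $Y\subset Z$ be the zero scheme of a section $s$ of $\cF|_Z$. Then
\[
s^![Z]^\vir=\{c(\cE\oplus\cF)\cap s(Y,X)\}_{d-\operatorname{rk}\cE-\operatorname{rk}\cF}.
\]
In particular, this class depends only on the $X$-scheme $Y$ and on $\cE\oplus\cF$.
\end{Lem}

\begin{proof}
We use Jouanolou's device. Embed $X$ in a projective space, and let $X'\to X$ parametrize the hyperplanes not containing a given point. Then $X'$ is affine. It is the complement of a hyperplane subbundle in a projective bundle, so pullback along $X'\to X$ is injective on the Chow groups of every $X$-scheme of finite type. We may thus replace $X$ by $X'=\Spec R$.

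Write $Z=\Spec R[T_1,\dots,T_l]/J$. As $Z\to X$ is unramified, there are $f_i\in J$ with $df_i\equiv dT_i$ modulo $J$. The scheme $f_1=\dots=f_l=0$ is \'etale over $X$ along $Z$. So $Z$ is closed in an affine \'etale $X$-scheme $U$, with ideal $I$ say.

Lift the surjection $\cE^\vee\to I/I^2$ to a map $\cE^\vee\to I$. After inverting a function congruent to $1$ modulo $I$, this is a section $e$ of $\cE$ on $U$ with zero scheme $Z$. Extend $s$ to $U$. Then $Y$ is the zero scheme of $(e,s)$, and $s^!e^![U]=(e,s)^![U]$ by \cite[\S6.5]{Fu}. By \cite[Prop.~6.1(a)]{Fu} these are the two sides of the assertion.
\end{proof}

\begin{Lem}\label{resid}
Let $Z$ be a projective $O$-scheme, and let $s$ be a section of a bundle $\cF$ of rank $f\geq1$ without zeros on the generic fibre. For every cycle $\xi$ on $Z$ we have, in the Chow group of the special fibre,
\[
(ps)^!\xi=s^!\xi+c_{f-1}(\cF)\cap(\dv(p)\cdot\xi).
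\]
\end{Lem}

\begin{proof}
We may assume that $Z$ is integral and $\xi=[Z]$. If $p=0$ on $Z$, both $(ps)^!\xi$ and $s^!\xi$ equal $c_f(\cF)\cap\xi$. Moreover $\dv(p)\cdot\xi=0$, because the line bundle of $\dv(p)$ is trivial.

Otherwise we blow up the zero scheme of $s$. Then $s$ spans a subbundle $\cO(D)\subset\cF$ with $D$ vertical. Let $\cF'$ be the quotient. The excess intersection formula gives
\[
s^!\xi=c_{f-1}(\cF')\cap[D],\qquad (ps)^!\xi=c_{f-1}(\cF')\cap([D]+[\dv(p)]).
\]
Now $c_{f-1}(\cF)=c_{f-1}(\cF')+c_1(\cO(D))c_{f-2}(\cF')$. Since $D\cdot[\dv(p)]=\dv(p)\cdot[D]=0$ on the special fibre by \cite[Thm.~2.4]{Fu}, the lemma follows.
\end{proof}

\section{Special cycles}

Let $G=\mathrm U(V)$. Let $K\subset G(\mathbb A_{F_0,f})$ be a compact open subgroup which stabilizes $\widehat\Lambda=\Lambda\otimes\widehat{\mathbb Z}$ and acts trivially on $\Lambda/4\Lambda$. Choose $E$ containing the Galois closure of $F$, such that $A_0$, its $O_F$-action, its polarization $\lambda_0$ and its $4$-torsion points are defined over $E$, and such that $A_0$ has good reduction everywhere. All polarizations are required to induce complex conjugation on $O_F$.

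Let $\Sigma$ be the set of embeddings $F\to E$. Every module over $O_F\otimes O_E[1/N]$ is the direct sum of its components indexed by $\Sigma$. For an abelian scheme $A$ we write $H(A)=H_1^{\rm dR}(A)$ and $\Fil(A)=\ker(H(A)\to\Lie(A))$. If $(A,\lambda)$ is polarized and has an $O_F$-action, then $\Hom_{O_F}(A_0,A)$ carries the hermitian form
\[
(x,x')=\lambda_0^{-1}\circ x'^\vee\circ\lambda\circ x\in F.
\]
The same formula defines a form on homomorphisms of Tate modules or of Betti homology.

Let $S$ be the moduli space over $E$ of such $(A,\lambda)$ with $\operatorname{rk}\Lie(A)_\tau=r_\tau$, together with a $K$-orbit of isometries $\Hom_{O_F}(\widehat TA_0,\widehat TA)\cong\widehat\Lambda$. It is a smooth projective scheme, compare \cite{RSZ}. For $\sigma:E\to\CC$, let $V_\sigma$ be the hermitian space which agrees with $V$ at the finite places and has signature $(r_\tau,r_{\bar\tau})$ at $\sigma\tau$ for $\tau\in\Phi$. Then $S_\sigma(\CC)$ is the Shimura variety of $\mathrm U(V_\sigma)$ of level $K$.

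Models $\cS$ as in the introduction exist. For example, take the normalization in $S$ of the moduli scheme over $O_E[1/N]$ of polarized abelian varieties with level $4$ structure. The $O_F$-action extends by normality. For properness, note that a nonzero toric part in a semistable reduction would contribute to every $\Lie(A)_\tau$, whereas some $r_\tau$ is zero. We fix any model $\cS$.

The scheme $\cZ(t)$ of homomorphisms $x\in\Hom_{O_F}(A_0,A)$ with $(x,x)=t$ is finite and unramified over $\cS$, as in \cite[\S2]{KR}. It is empty unless $t$ is totally positive. Since $\lambda_0^{-1}x^\vee\lambda x=t$, the section $dx$ has no zero in characteristic $0$.

\begin{Lem}\label{obs}
The bundle $\cQ$ is an obstruction bundle for $\cZ(t)$.
\end{Lem}

\begin{proof}
\'Etale locally, let $I$ be the ideal of $\cZ(t)$. The obstruction to lifting $x$ modulo $I^2$ is a canonical element of $\Hom_{O_F}(\Fil(A_0),\Lie(A))\otimes I/I^2$. We have $\Fil(A_0)=\bigoplus_{\tau\notin\Phi}H(A_0)_\tau$, so the obstruction is a map $\cQ^\vee\to I/I^2$. These maps glue. The homomorphism $x$ lifts modulo the image of this map, so the image is all of $I/I^2$.
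\end{proof}

We define $[\cZ(t)]^\vir$ by (\ref{vir}).

\section{Changing the CM type}

We now work over $O$, with residue field $k$ and $W=W(k)\subset O$. After trivializing $H(A_0)_\tau$ we identify $\cL_\tau$ with $\Lie(A)_\tau$. Each $\tau\in\Sigma$ maps $O_F$ to $W$, and we write $\tau+1$ for its composite with the Frobenius of $W$. If $X$ is an abelian variety over $k$ with $O_F$-action, its covariant Dieudonn\'e module $M(X)=\bigoplus M(X)_\tau$ satisfies
\[
pM(X)_\tau\subset\mathsf VM(X)_{\tau+1}\subset M(X)_\tau,\qquad \Lie(X)_\tau=M(X)_\tau/\mathsf VM(X)_{\tau+1}.
\]

Let $B$ be such an abelian variety with all $M(B)_\tau$ of rank one. Its \emph{type} is the set $\Psi$ of all $\tau$ with $\Lie(B)_\tau\neq0$. This need not be a CM type. By Grothendieck--Messing theory \cite{Me}, $B$ lifts uniquely with its $O_F$-action to every $O/p^\nu$, because the Hodge filtration must be $\bigoplus_{\tau\notin\Psi}H(B)_\tau$. Thus $B$ is defined over every $O$-scheme $T$ on which $p$ is nilpotent. It is constant modulo $p$, and $H(B_T)=M(B)\otimes_W\cO_T$. Put $\cQ_\Psi=\bigoplus_{\tau\notin\Psi}\cL_\tau$.

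Mark an element $\mu\in\Psi$. Let $l\geq1$ be minimal such that $\mu':=\mu+l$ does not lie in $\Psi\setminus\{\mu\}$. (The case $\mu'=\mu$ is allowed.) Define an isogeny $\Pi:B\to B'$ over $k$, of degree $p^l$, by
\begin{equation}\label{Pi}
M(B')_\tau=\begin{cases}p^{-1}M(B)_\tau&\text{if }\tau\in\{\mu+1,\dots,\mu+l\},\\ M(B)_\tau&\text{otherwise.}\end{cases}
\end{equation}
One checks directly that this is a Dieudonn\'e module, of type $\Psi'=(\Psi\setminus\{\mu\})\cup\{\mu'\}$. We mark $\mu'\in\Psi'$. Then
\begin{equation}\label{bundles}
\cQ_\Psi\oplus\cL_\mu=\cQ_{\Psi'}\oplus\cL_{\mu'}.
\end{equation}

Starting from $(B_0,\Psi_0,\mu_0)=(A_0,\Phi,\tau_0)$ and iterating, we obtain triples $(B_i,\Psi_i,\mu_i)$ and isogenies $\Pi_i:A_0\to B_i$ modulo $p$. Let $0=l_0<l_1<\cdots$ be the integers $l\geq0$ with $\tau_0+l\notin\Phi\setminus\{\tau_0\}$. Then
\[
\mu_i=\tau_0+l_i,\qquad\Psi_i=(\Phi\setminus\{\tau_0\})\cup\{\mu_i\},\qquad\deg\Pi_i=p^{l_i}.
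\]
The kernel of $\Pi_i$ is $\mathfrak P$-primary, where $\mathfrak P=\tau_0^{-1}(\fq)$. Let $\lambda_i$ be the quasi-polarization of $B_i$ over $k$ with $\Pi_i^*\lambda_i=\lambda_0$.

The set $\Psi_i$ is a CM type if and only if $\mu_i\in\{\tau_0,\bar\tau_0\}$. Write $q=p^f$. If $\fp$ is inert, the Frobenius orbit of $\tau_0$ has length $2f$ and $\bar\tau_0=\tau_0+f$. If $\fp$ is split, the orbit has length $f$ and does not contain $\bar\tau_0$. In both cases $\Psi_i$ is a CM type exactly when $l_i=jf$ for some $j$. Every $j\geq0$ occurs, and then $\mu_i=\tau_j$. For such $i$ the Hodge filtration is isotropic, so a multiple of $\lambda_i$ lifts to a polarization. Hence $B_i$ comes from a quasi-polarized abelian scheme over $O$, which we call $A_j$.

For every $i$, consider the functor on $\cS_O$-schemes $T$ with $p$ nilpotent which parametrizes the $O_F$-linear $x:B_i\to A$ such that $x\circ\Pi_i$ has norm $t$ modulo $p$.

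\begin{Lem}\label{Zi}
This functor is the $p$-adic completion of a finite unramified $\cS_O$-scheme $\cZ_{B_i}$ with obstruction bundle $\cQ_{\Psi_i}$. Moreover:
\begin{enumerate}
\item[(i)] If $B_i=A_j$, then $\cZ_{B_i}=\cZ_j(t)$.
\item[(ii)] If $\Psi_i$ is not a CM type, then $p$ is nilpotent on $\cZ_{B_i}$.
\item[(iii)] $\cZ_{B_i}$ is empty for large $i$.
\end{enumerate}
\end{Lem}

\begin{proof}
Modulo $p^\nu$ the functor is an open and closed part of an unramified scheme of homomorphisms. Modulo $p$ it is the closed subscheme of $\cZ(t)$ on which the universal homomorphism kills $\ker\Pi_i$. So it is finite modulo every $p^\nu$. In case (i) it is the completion of $\cZ_j(t)$, by the definition of $\lambda_i$.

In case (ii), neither $\tau_0$ nor $\bar\tau_0$ lies in $\Psi_i$. A $T$-valued point $x$ therefore maps $H(B_i)_{\tau_0}$ and $H(B_i)_{\bar\tau_0}$ into $\Fil(A)$, which is isotropic. Hence the pairing of these two line bundles induced by $x^*\lambda$ vanishes. But $x^*\lambda=t\lambda_i$ modulo $p$, so this pairing is the base change of a fixed nonzero $W$-bilinear form. Thus a power of $p$ independent of $T$ vanishes on $T$. This proves (ii) and the representability in this case.

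The proof of Lemma \ref{obs} gives the obstruction bundle. Finally, for each $a\geq1$ some $\Pi_i$ has kernel $A_0[\mathfrak P^a]$. A homomorphism which factors through it has norm in $(\deg\lambda_0)^{-1}(\mathfrak P\bar{\mathfrak P})^a$. This proves (iii).
\end{proof}

On $\cZ_{B_i}$ we write $dx$ for the $\mu_i$-component of the differential of the universal homomorphism $x$, viewed as a section of $\cL_{\mu_i}$. It has no zero on the generic fibre. Some $\cL_{\mu_i}$ may have rank $0$, but only in case (ii).

\begin{Pro}\label{key}
Let $B=B_i$ and $B'=B_{i+1}$, with universal homomorphisms $x$ and $x'$. The relation $x=x'\circ\Pi$ modulo $p$ defines an isomorphism of $\cS_O$-schemes between the zero scheme of $dx$ in $\cZ_B$ and the zero scheme of $p\cdot dx'$ in $\cZ_{B'}$.
\end{Pro}

\begin{proof}
On both schemes $p$ is nilpotent. Put $\Theta=\Sigma\setminus(\Psi\setminus\{\mu\})$. The complements of $\Psi$ and $\Psi'$ are $\Theta\setminus\{\mu\}$ and $\Theta\setminus\{\mu'\}$. By (\ref{Pi}) and the minimality of $l$, in suitable bases
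\begin{equation}\label{comp}
\Pi\text{ acts as }p\text{ in degree }\mu',\text{ and as }1\text{ in every other degree }\tau\in\Theta.
\end{equation}

\textbf{Claim.} \emph{On the zero scheme of $dx$ in $\cZ_B\otimes O/p$, the homomorphism $x$ factors through $\Pi$.}

The locus where $x$ kills $\ker\Pi$ is a closed subscheme. So it suffices to consider points with values in Artin local $O/p$-algebras $R$ with residue field $k$.

First let $R=k$ and $M=M(A)$. The condition $dx=0$ says $xM(B)_\mu\subset\mathsf VM_{\mu+1}$. Since $\mathsf VM(B)_{\mu+1}=pM(B)_\mu$, it follows that $xM(B)_{\mu+1}\subset pM_{\mu+1}$. If $\tau\in\Psi$ and $xM(B)_\tau\subset pM_\tau$, then
\[
\mathsf V\,xM(B)_{\tau+1}=p\,xM(B)_\tau\subset p^2M_\tau\subset p\mathsf VM_{\tau+1}.
\]
By induction, $xM(B)_\tau\subset pM_\tau$ for $\tau=\mu+1,\dots,\mu+l$. So $x$ factors through $\Pi$.

Now let $J\subset R$ be an ideal of square zero, and suppose that $x=x'\circ\Pi$ over $R/J$. The crystal of $x'$ gives a map $H(B'_R)\to H(A_R)$ whose composite with $\Pi$ is the map induced by $x$. Since $x$ is defined over $R$ and $dx=0$, the map $H(B_R)_\tau\to\Lie(A_R)_\tau$ vanishes for all $\tau\in\Theta$. By (\ref{comp}), the map $H(B'_R)_\tau\to\Lie(A_R)_\tau$ vanishes for $\tau\in\Theta\setminus\{\mu'\}$. Thus $x'$ respects the Hodge filtrations and lifts to $R$. By rigidity $x=x'\circ\Pi$ over $R$. Induction on the length of $R$ proves the claim.

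Let $T$ be an $\cS_O$-scheme on which $p$ is nilpotent. By the claim, a $T$-valued point of either scheme comes from a unique point $x'$ of $\cZ_{B'}$ over $T\otimes O/p$. As $p$ is odd, the divided powers on $p\cO_T$ are nilpotent, so Grothendieck--Messing theory applies. Let $a_\tau\in\cL_\tau(T)$ be the components of the map $H(B'_T)\to\Lie(A_T)$ given by the crystal of $x'$. Consider the equations
\[
a_\tau=0\quad(\tau\in\Theta\setminus\{\mu'\}),\qquad p\,a_{\mu'}=0.
\]
They say that $x'$ lifts to $T$ and satisfies $p\cdot dx'=0$. By (\ref{comp}) they also say that $x=x'\circ\Pi$ lifts to $T$ and satisfies $dx=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Put $D_i=(dx)^![\cZ_{B_i}]^\vir$. We view all these classes on the special fibre of $\cZ(t)_O$. By Proposition \ref{key}, Lemma \ref{segre} and (\ref{bundles}),
\[
D_{i-1}=(p\cdot dx)^![\cZ_{B_i}]^\vir.
\]
If $\Psi_i$ is not a CM type, then $\cZ_{B_i}$ is supported in the special fibre. In this case $D_{i-1}$ and $D_i$ both equal $c_{\rm top}(\cL_{\mu_i})\cap[\cZ_{B_i}]^\vir$. If $B_i=A_j$, then Lemma \ref{resid} gives
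\[
D_{i-1}=D_i+c_{r_{\tau_j}-1}(\cL_{\tau_j})\cap\bigl(\dv(p)\cdot[\cZ_j(t)]^\vir\bigr).
\]
Since $D_i=0$ for large $i$, the theorem follows by summation.
\end{proof}

\section{Green forms and degrees}

We fix $\sigma:E\to\CC$ and omit it from the notation. Each real place $v$ of $F_0$ lies below a unique $\tau\in\Phi$. We write $(r_v,s_v)=(r_\tau,r_{\bar\tau})$, $\cP_v=\cL_\tau$ and $\cQ_v=\cL_{\bar\tau}$. Let $\mathbb D_v$ be the space of negative $s_v$-planes $z_v\subset V_v$, and let $\mathbb D=\prod_v\mathbb D_v$. Then
\[
S(\CC)=G(F_0)\backslash\mathbb D\times G(\mathbb A_{F_0,f})/K.
\]
At the point $[z,g]$ we have $\Hom_{O_F}(H_1(A_0),H_1(A))=V\cap g\widehat\Lambda$. The fibres of $\cP_v$ and $\cQ_v$ are $V_v/z_v$ and $z_v^\vee$. We give them the metrics induced by the hermitian form, so their Chern forms are invariant.

The bundle with fibre $V_v$ is flat, so $c(\cP_v)c(\cQ_v^\vee)=1$ in real cohomology. In degrees $n$ and $n-1$ this gives
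\begin{equation}\label{rel}
c_{r_v}(\cP_v)c_{s_v}(\cQ_v)=0,\qquad c_{r_v}(\cP_v)c_{s_v-1}(\cQ_v)=c_{r_v-1}(\cP_v)c_{s_v}(\cQ_v).
\end{equation}
For example, let $v=v(\sigma)$ and $\alpha=c_{s_v-1}(\cQ_v)^{r-1}\prod_{w\neq v}c_{s_w}(\cQ_w)^{r_w-1}$. On the compact dual of $\mathbb D$, the class $\alpha c_{r-1}(\cP)c_m(\cQ)$ is that of a point. So $\kappa\neq0$ for this $\alpha$, by Hirzebruch proportionality.

A vector $x\in V_v$ defines a holomorphic section $e_{x,v}=(\,\cdot\,,x)$ of $\cQ_v$. The analytic space $\cZ(t)(\CC)$ is uniformized by the zero schemes of the sections $(e_{x,v})_v$ of $\cQ$, where $x\in V\cap g\widehat\Lambda$ has norm $t$. These sections are transversal to zero. Hence the generic fibre $Z(t)$ of $\cZ(t)$ is smooth of codimension $m$, and its virtual class is its fundamental class.

We recall the Mathai--Quillen forms of a holomorphic section $e$ of a hermitian bundle of rank $m$. In a unitary frame, let $\Omega$ be $\frac{i}{2\pi}$ times the curvature matrix, and let $\Xi_{ab}=\frac{i}{2\pi}(\nabla e)_a\wedge\overline{(\nabla e)_b}$. With a variable $\epsilon$, put
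\begin{equation}\label{MQ}
\begin{split}
\varphi(e,\epsilon)&=\det(\epsilon+\Omega)\exp\bigl(-\|e\|^2+\tr((\epsilon+\Omega)^{-1}\Xi)\bigr)\\
&=\exp(-\|e\|^2)\sum_{h\geq0}\frac1{h!}\,[X^h]\det(\epsilon+\Omega+X\Xi).
\end{split}
\end{equation}
Here $[X^h]$ denotes the coefficient of $X^h$. The two expressions agree because $\det(1+XC)=(1-X\tr C)^{-1}$ if $C$ is a column of $1$-forms times a row of $1$-forms. The first shows that $\varphi(e,\epsilon)$ is multiplicative in orthogonal sums. Write $\varphi(e,\epsilon)=\varphi(e)+\epsilon\,\nu(e)+\cdots$.

We use the following result of Bismut, Gillet and Soul\'e \cite[\S3(d)--(f)]{BGS}, with $dd^c=\frac{i}{2\pi}\partial\bar\partial$. One has $dd^c\nu(\sqrt a\,e)=-a\frac{\partial}{\partial a}\varphi(\sqrt a\,e)$. If $e$ is transversal to zero, then
\begin{equation}\label{green}
\mathfrak g(e)=\int_1^\infty\nu(\sqrt a\,e)\,\frac{da}{a}\qquad\text{satisfies}\qquad dd^c\mathfrak g(e)+\delta_{\{e=0\}}=\varphi(e).
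\end{equation}
The integral converges absolutely in $L^1_{\rm loc}$. We define
\[
\mathfrak g(t,y)=\sum_{x\in V\cap g\widehat\Lambda,\ (x,x)=t}\mathfrak g\bigl((\sqrt{4\pi y_v}\,e_{x,v})_v\bigr).
\]
The sum converges because of the Gaussian factor. For $m=1$ this is Kudla's Green function. For $m>1$ compare \cite{GS}, \cite{FH}.

For the next two lemmas we fix $v$ with $s_v\geq1$ and write $(r,s)$ for $(r_v,s_v)$. Fix a base point of $\mathbb D_v$. For $x\in V_v$, let $P$ and $-R$ be the norms of its positive and negative parts at this point, so that $(x,x)=P-R$. Put $\varphi_s(x)=\varphi(e_{x,v})$ and $\varphi_{s-1}(x)=\nu(e_{x,v})$. Let
\[
\ell_j(P)=\binom{r+j-1}{j}^{-1}\sum_{h=0}^j\binom{r+j-1}{j-h}\frac{(-P)^h}{h!}
\]
be the Laguerre polynomial with parameter $r-1$, normalized by $\ell_j(0)=1$. Put $f_j(x)=\ell_j(P)e^{-R}$.

\begin{Lem}\label{lag}
Let $j\in\{s-1,s\}$, and let $\beta$ be an invariant form of type $(rs-j,rs-j)$ on $\mathbb D_v$. Then $\varphi_j(x)\wedge\beta=f_j(x)\,c_j(\cQ_v)\wedge\beta$ at the base point.
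\end{Lem}

\begin{proof}
Write nearby planes as graphs of $r\times s$ matrices $(w_{ia})$ in orthonormal bases. Let $x_1,\dots,x_r$ be the coordinates of the positive part of $x$. At $w=0$ we have $\|e_{x,v}\|^2=R$ and $(\nabla e_{x,v})_a=\sum_i\bar x_i\,dw_{ia}$, and
\[
(\Omega+X\Xi)_{ab}=\frac{1}{2\pi\sqrt{-1}}\sum_{i,i'}C_{ii'}\,dw_{ia}\wedge d\bar w_{i'b},\qquad C_{ii'}=\delta_{ii'}-X\bar x_ix_{i'}.
\]
Denote this matrix of forms by $\Omega_C$, for an arbitrary $r\times r$ matrix $C$. Up to a constant, its principal minor with indices $a_1<\dots<a_j$ is $\sum_{I,I'}C_{i_1i'_1}\cdots C_{i_ji'_j}\,\theta_I\wedge\bar\theta_{I'}$, where
\[
\theta_I=\sum_\pi\operatorname{sgn}(\pi)\,dw_{i_1a_{\pi(1)}}\wedge\dots\wedge dw_{i_ja_{\pi(j)}}.
\]
The form $\theta_I$ is symmetric in $i_1,\dots,i_j$. So $c_j(\Omega_C)\wedge\beta$ is a linear function of $\Sym^j(C)$. It is invariant under conjugation of $C$ by $\mathrm U(r)$. By Schur's lemma it is a multiple of $\tr\Sym^j(C)$, and $C=1$ determines the multiple.

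Our matrix $C$ has eigenvalues $1-XP,1,\dots,1$. Therefore
\[
\tr\Sym^j(C)=\sum_h\binom{r+j-1}{j-h}(-XP)^h.
\]
By (\ref{MQ}) we have $\varphi_j(x)=e^{-R}\sum_h\frac1{h!}[X^h]c_j(\Omega+X\Xi)$, and the lemma follows.
\end{proof}

Let $\psi$ be the standard additive character of $\mathbb A_{F_0}/F_0$. At every place $v$ we use the self-dual measure on $F_{0,v}$, and the measure on $V_v$ which is self-dual for $\psi_v(\tr_{F/F_0}(x,x'))$. For a Schwartz function $f$ on $V_v$, let $I_t(f)$ be the density at $t\neq0$ of the image of $f(x)dx$ under $x\mapsto(x,x)$. For finite $v$ we define $\delta_v(t)=I_t(1_{\Lambda_v})$. At a definite real place, the same construction applied to the function $1$ gives the number $\delta_v(t)$ of the introduction.

\begin{Lem}\label{orb}
For real $t\neq0$ and $a>0$,
\begin{align*}
I_t\bigl(f_s(\sqrt a\,\cdot)\bigr)&=(-1)^s\,\frac{(2\pi)^n}{\Gamma(n)}\,t_+^{n-1},\\
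I_t\bigl(f_{s-1}(\sqrt a\,\cdot)\bigr)&=(-1)^{s-1}\,\frac{(2\pi)^n}{\Gamma(n)}\;a\int_0^\infty\bigl((t+R)_+^{n-1}-t_+^{n-1}\bigr)e^{-aR}\,dR.
\end{align*}
\end{Lem}

\begin{proof}
The image of $dx$ under $x\mapsto(P,R)$ is $\frac{(2\pi)^n}{\Gamma(r)\Gamma(s)}P^{r-1}R^{s-1}dP\,dR$. Put $P=t+R$ and $h_j(R)=(t+R)^{r+j-1}e^{-aR}$. Rodrigues' formula reads
\[
\ell_j(aP)\,P^{r-1}e^{-aR}=\frac{\Gamma(r)}{\Gamma(r+j)}\,h_j^{(j)}(R).
\]
We integrate by parts $s-1$ times over $R>\max(0,-t)$. The boundary terms vanish, because they contain a factor $R$ and a factor $t+R$. This gives
\[
I_t\bigl(f_j(\sqrt a\,\cdot)\bigr)=(-1)^{s-1}\frac{(2\pi)^n}{\Gamma(r+j)}\int_{\max(0,-t)}^\infty h_j^{(j-s+1)}(R)\,dR.
\]
For $j=s$ the integral is $-t_+^{n-1}$. For $j=s-1$ it is $\int_{\max(0,-t)}^\infty(t+R)^{n-2}e^{-aR}dR$, and one more integration by parts gives the stated expression.
\end{proof}

We need the Siegel--Weil formula in the following form, which expresses the equality of the Tamagawa numbers of $\mathrm U(V)$ and $\mathrm U(x^\perp)$, see \cite{We}. For $t\neq0$, a Schwartz function $f=\otimes f_v$, and the invariant probability measure $dg$,
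\begin{equation}\label{SW}
\int_{G(F_0)\backslash G(\mathbb A_{F_0})}\ \sum_{x\in V,\ (x,x)=t}f(g^{-1}x)\,dg=\prod_vI_t(f_v).
\end{equation}
The next statement is the geometric Siegel--Weil formula, which goes back to Kudla and Millson \cite{KM}. We include the proof because we need its sign and normalization. Put $\delta(t)=\prod_v\delta_v(t)$.

\begin{Pro}\label{geom}
Let $\gamma$ be a polynomial of degree $\dim S-m$ in the Chern classes of the $\cL_\tau$. Then
\[
\deg(\gamma\cap[Z(t)])=(-1)^m\,\delta(t)\,\deg\bigl(\gamma\,c_m(\cQ)\cap[S]\bigr).
\]
The same holds for the cycle attached to any $K$-stable lattice, integral or not.
\end{Pro}

\begin{proof}
By (\ref{green}), the left side is $\int_{S(\CC)}\sum_x\varphi((e_{x,v})_v)\wedge\gamma$. The form $\gamma$ is a sum of products of invariant forms on the factors $\mathbb D_v$. By Lemma \ref{lag}, the integrand is therefore the invariant form $c_m(\cQ)\wedge\gamma$ multiplied by the sum in (\ref{SW}). Here $f_v=f_{s_v}$ at indefinite places and $f_v=1_{\Lambda_v}$ at finite places. At definite places, $f_v=1$ on the vectors of norm $t$. Now apply (\ref{SW}) and the first formula of Lemma \ref{orb}.
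\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By multiplicativity,
\[
\nu\bigl((e_v)_v\bigr)=\sum_{v:\,s_v\geq1}\nu(e_v)\wedge\prod_{w\neq v}\varphi(e_w).
\]
Take $e_v=\sqrt{4\pi ay_v}\,e_{x,v}$, sum over $x$, and integrate against $c_r(\cP)\alpha$. By Lemma \ref{lag}, (\ref{SW}) and Lemma \ref{orb}, the term with index $v$ contributes
\[
(-1)^{m-s_v}\,\delta^v(t)\,I_t\bigl(f_{s_v-1}(\sqrt{4\pi ay_v}\,\cdot)\bigr)\int_{S(\CC)}c_r(\cP)\,\alpha\,c_{s_v-1}(\cQ_v)\prod_{w\neq v}c_{s_w}(\cQ_w).
\]
By (\ref{rel}), the last integral is $0$ for $v\neq v(\sigma)$ and $(-1)^m\kappa$ for $v=v(\sigma)$. Insert the second formula of Lemma \ref{orb} and integrate against $da/a$ over $a\geq1$. This gives the theorem.
\end{proof}

\section{Representation densities}

We return to the notation of Section 3. The density $\delta_\fp(t)$ depends only on $\ord_\fp t$, since all units are norms from $O_{F,\fp}$.

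\begin{Lem}\label{dens}
There is a polynomial $Q_\fp$ such that
\[
\sum_a\delta_\fp(\varpi^a)T^a=\frac{Q_\fp(T)}{(1-T)(1-z_\fp T)}.
\]
If $\Lambda_\fp$ is self-dual, then $Q_\fp=1-z_\fp/q$.
\end{Lem}

\begin{proof}
The function $\delta_\fp$ is the Fourier transform of $b\mapsto\int_{\Lambda_\fp}\psi_\fp(b(x,x))dx$. Let $g_a$ be the value of this function for $\ord_\fp b=-a$. Integrating over the sets $\ord_\fp b=\text{const}$ gives
\[
\delta_\fp(\varpi^a)-\delta_\fp(\varpi^{a-1})=q^a(g_a-g_{a+1}).
\]
The lattice $\Lambda_\fp$ has an orthogonal basis. For $a\geq0$, the mean value of $\psi_\fp(\varpi^{-a}x\bar x)$ on $O_{F,\fp}$ is $(\eta(\fp)/q)^a$. So $g_a$ is a constant times $(z_\fp/q)^a$ for large $a$. In the self-dual case $g_a=(z_\fp/q)^a$ for all $a\geq0$. Since $\delta_\fp(\varpi^a)=0$ for $a<0$, both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Choose an embedding $O\to\CC$ and view $S$, $A_0$ and $A_j$ over $\CC$. Let
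\[
L_j=\Hom_{O_F}(H_1(A_j),H_1(A_0)).
\]
The quasi-polarizations make this a hermitian lattice of rank one. Composition gives an isometry
\[
\Hom_{O_F}(H_1(A_0),H_1(A))\otimes L_j\cong\Hom_{O_F}(H_1(A_j),H_1(A)).
\]
So the generic fibre $Z_j(t)$ of $\cZ_j(t)$ is the special cycle attached to $\Lambda\otimes L_j$ and to the CM type $\Phi_j$ of $A_j$. The unitary group and the complex Shimura variety are unchanged. We have $r_\tau\geq1$ for all $\tau\in\Phi_j$, so Section 4 applies to this datum.

\textbf{Claim.} \emph{At a finite place $v\neq\fp$, the lattice $L_j$ has a generator of norm $1$. At $\fp$ it has a generator of norm $\varpi^j$.}

For $v\nmid p$, the isogeny $A_0\to A_j$ over $k$ identifies the Tate modules together with their pairings, which proves the assertion. For $v\mid p$ all units are norms, so only the valuation of the norm of a generator $h$ matters. Now $h$ is an isomorphism of Tate modules, and it pulls back $\lambda_0$ to $(h,h)$ times the quasi-polarization of $A_j$. Comparing degrees, we see that $(\mathrm Nv)^{2\ord_v(h,h)}$ is the square of the degree of the $v$-part of the isogeny $A_0\to A_j$. This degree is $q^j$ for $v=\fp$ and $1$ otherwise. The claim is proved.

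Scaling the form at $\fp$ by $\varpi^j$ multiplies the self-dual measure by $q^{-nj}$, and the change of variable in $t$ contributes $q^j$. Thus the product of the densities of $\Lambda\otimes L_j$ is
\[
\delta^\fp(t)\,q^{(1-n)j}\,\delta_\fp(t\varpi^{-j}).
\]
Let $m_j$ be the rank of $\cQ_{\Phi_j}$. If $\tau_j=\bar\tau_0$, then $m_j=m-r_{\bar\tau_0}+r\equiv m+n$ modulo $2$. Together with the second relation in (\ref{rel}), this shows for all $j$ that
\[
(-1)^{m_j}\deg\bigl(\alpha\,c_{r_{\tau_j}-1}(\cL_{\tau_j})\,c_{m_j}(\cQ_{\Phi_j})\cap[S]\bigr)=\eta(\fp)^{nj}\kappa.
\]
Proposition \ref{geom} now gives
\[
\deg\bigl(\alpha\,c_{r_{\tau_j}-1}(\cL_{\tau_j})\cap[Z_j(t)]\bigr)=\kappa\,\delta^\fp(t)\,z_\fp^{\,j}\,\delta_\fp(t\varpi^{-j}).
\]

Since $\cZ_j(t)$ is proper over $O$, degrees are preserved by specialization \cite[\S20.3]{Fu}. So the degree of $\alpha$ on the $j$-th term of Theorem \ref{A} is $\ord_\fq(p)$ times this number. Summing over $j$ proves the formula. The self-dual case follows from Lemma \ref{dens}.
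\end{proof}

\section{The Eisenstein series}

Consider the representation of $\mathrm{SL}_2(\mathbb A_{F_0})$ obtained by unnormalized induction from $\eta^n|\cdot|^{n+2u}$. A local section is determined by its restriction to the big Bruhat cell, which is a function of $b\in F_{0,v}$. At a finite place, the functions which occur are the locally constant ones that are proportional to $\eta^n(b)|b|^{-n-2u}$ for large $|b|$. For $t\neq0$, the $t$-th coefficient of the Eisenstein series of a factorizable section is the product of the Fourier transforms of these functions. We define $\Eis(\zeta,u)$ by the three choices below, so that
\[
\Eis_t(y,u)=\prod_v\delta_v(t,u),\qquad\delta_v(t,0)=\delta_v(t).
\]

\emph{Places $v\mid N$.} We take the function $\max(1,|b|)^{-2u}\int_{\Lambda_v}\psi_v(b(x,x))dx$. Up to a root of unity, this is the standard Siegel--Weil section of $1_{\Lambda_v}$.

\emph{Primes $\fp\nmid N$.} Put $z=z_\fp q^{-2u}$. The spherical section gives the function $g^0(b)=(z/q)^{\max(0,-\ord_\fp b)}$, whose Fourier transform at $\varpi^a$ is $(1-z/q)\sum_{j=0}^az^j$. Write $Q_\fp=\sum c_aT^a$ and take the function $(1-z/q)^{-1}\sum_ac_aq^{-a}g^0(\varpi^ab)$. For self-dual $\Lambda_\fp$ this is the spherical section multiplied by $L_\fp(n+2u,\eta^n)/L_\fp(n,\eta^n)$. In general it is the combination of oldforms which gives the Siegel--Weil section at $u=0$. We have
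\[
\sum_a\delta_\fp(\varpi^a,u)T^a=\frac{Q_\fp(T)}{(1-T)(1-zT)}.
\]
Differentiating with respect to $u$ gives
\begin{equation}\label{derfin}
\delta_\fp'(t,0)=-2\log q\,\sum_{j\geq1}z_\fp^{\,j}\,\delta_\fp(t\varpi^{-j}).
\end{equation}

\emph{Real places.} We take the standard section of weight $n$, multiplied by $i^n\pi^{-u}\Gamma(n+u)/\Gamma(n)$. In classical notation the standard section gives the function $y_v^u(b+iy_v)^{-n}|b+iy_v|^{-2u}$. The classical formula for its Fourier transform (see \cite{Sh}) yields
\[
\delta_v(t,u)=\frac{(2\pi)^n}{\Gamma(n)}\,\frac{(4\pi y_v)^u}{\Gamma(u)}\int_0^\infty(t_v+\xi)_+^{n-1+u}\,\xi^{u-1}e^{-4\pi y_v\xi}\,d\xi.
\]
Subtracting and adding $(t_v)_+^{n-1+u}$ under the integral, we find
\begin{equation}\label{derinf}
\delta_v'(t,0)=\delta_v(t)\log|t_v|+\frac{(2\pi)^n}{\Gamma(n)}\int_0^\infty\bigl((t_v+\xi)_+^{n-1}-(t_v)_+^{n-1}\bigr)e^{-4\pi y_v\xi}\,\frac{d\xi}{\xi}.
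\end{equation}

The arithmetic degree in Theorem \ref{D} is the height of $[\cZ(t)]^\vir$ with respect to $\hat c_r(\cP)\hat\alpha$, plus $\frac12\sum_\sigma\int\mathfrak g(t,y)\wedge c_r(\cP)\alpha$, see \cite[\S2]{BoGS}. The section $dx$ splits it into local terms.

\begin{Lem}\label{height}
This arithmetic degree is represented by
\[
\sum_{\fq\nmid N}\Int_\fq(t)\log\mathrm N\fq+\frac12\sum_{\sigma:E\to\CC}\Bigl(\int_{S_\sigma(\CC)}\mathfrak g(t,y)\wedge c_r(\cP)\alpha-\kappa\,\delta(t)\log|t_{v(\sigma)}|\Bigr).
\]
\end{Lem}

\begin{proof}
Represent the virtual class by a cycle on $\cZ(t)$, and let $Y$ be one of its components. If $Y$ lies above $\fq$, its height is $\deg(\alpha\cap(dx)^![Y])\log\mathrm N\fq$.

If $Y$ is horizontal, blow it up so that $dx$ spans a subbundle $\cO(D)\subset\cP$ with $D$ vertical. On the complex fibre at $\sigma$, with $v=v(\sigma)$, we have $V_v/z_v=\CC x\oplus x^\perp/z_v$. This splitting is holomorphic and orthogonal, and $\|dx\|^2=t_v$. So the Whitney formula has no Bott--Chern term, and
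\[
\hat c_r(\cP)=\bigl(D,(-\log t_{v(\sigma)})_\sigma\bigr)\cdot\hat c_{r-1}(\cP/\cO(D)).
\]
As in the proof of Lemma \ref{resid}, the finite part of this product is $(dx)^![Y]$. Summed over all $Y$, the term at $\sigma$ is $-\frac12\log t_{v(\sigma)}$ times $\deg(\alpha\,c_{r-1}(\cP)\cap[Z(t)])$. By Proposition \ref{geom} this degree is $\kappa\,\delta(t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Regard $F_0$ as a subfield of $E$ by means of $\tau_0$, and group the terms of Lemma \ref{height} according to the places of $F_0$.

A prime $\fp\nmid N$ is unramified over $p$, so $\sum_{\fq\mid\fp}\ord_\fq(p)\log\mathrm N\fq=[E:F_0]\log q$. By Theorem \ref{B} and (\ref{derfin}), the contribution of $v=\fp$ is
\[
-\tfrac12[E:F_0]\,\kappa\,\delta^v(t)\,\delta_v'(t,0).
\]
A real place $v$ equals $v(\sigma)$ for exactly $[E:F_0]$ embeddings $\sigma$. By Theorem \ref{C} and (\ref{derinf}), its contribution is given by the same expression. These are the terms with $v\nmid N$ in the product rule for $-\frac12[E:F_0]\kappa\,\Eis_t'(y,0)$.

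It remains to show that $\kappa\,\delta^v(t)\delta_v'(t,0)\in\QQ\log p$ if $v\mid p\mid N$. Put $c=\operatorname{vol}(O_{F_0,v})\operatorname{vol}(\Lambda_v)$. By its definition, $\delta_v(t,u)/c$ is a polynomial in $p^{-2u}$ with rational coefficients. Since $n\geq2$, the space $V_v$ represents $t$. If we replace $\Lambda_v$ by $p^{-a}\Lambda_v$ for large $a$, the density at $v$ therefore becomes a nonzero rational multiple of $c$. By Proposition \ref{geom}, the product of this density with $\kappa\,\delta^v(t)$ is an intersection number, hence rational. So $\kappa\,\delta^v(t)\,c\in\QQ$, which completes the proof.
\end{proof}

\begin{thebibliography}{BoGS}
\bibitem[BGS]{BGS} J.-M. Bismut, H. Gillet, C. Soul\'e, \emph{Complex immersions and Arakelov geometry}, The Grothendieck Festschrift I, Birkh\"auser, 1990.
\bibitem[BoGS]{BoGS} J.-B. Bost, H. Gillet, C. Soul\'e, \emph{Heights of projective varieties and positive Green forms}, J. Amer. Math. Soc. 7 (1994).
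\bibitem[BH]{BH} J. H. Bruinier, B. Howard, \emph{Arithmetic volumes of unitary Shimura varieties}, arXiv:2105.11274.
\bibitem[Ch]{Ch} R. C. Chen, \emph{Co-rank 1 arithmetic Siegel--Weil I: local non-Archimedean}, arXiv:2405.01426.
\bibitem[Fu]{Fu} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
\bibitem[FH]{FH} J. Funke, E. Hofmann, \emph{The construction of Green currents and singular theta lifts for unitary groups}, arXiv:1903.00262.
\bibitem[GS]{GS} L. E. Garcia, S. Sankaran, \emph{Green forms and the arithmetic Siegel--Weil formula}, Invent. Math. 215 (2019).
\bibitem[Gu]{Gu} Z. Guo, \emph{Modular heights of unitary Shimura varieties III: proof of the main theorem}, arXiv:2606.19158.
\bibitem[He]{He} D. Helm, \emph{A geometric Jacquet--Langlands correspondence for $U(2)$ Shimura varieties}, Israel J. Math. 187 (2012).
\bibitem[Ku]{Ku} S. Kudla, \emph{Special cycles and derivatives of Eisenstein series}, Heegner points and Rankin $L$-series, MSRI Publ. 49, 2004.
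\bibitem[KM]{KM} S. Kudla, J. Millson, \emph{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES 71 (1990).
\bibitem[KR]{KR} S. Kudla, M. Rapoport, \emph{Special cycles on unitary Shimura varieties II: global theory}, J. reine angew. Math. 697 (2014).
\bibitem[KRY]{KRY} S. Kudla, M. Rapoport, T. Yang, \emph{Derivatives of Eisenstein series and Faltings heights}, Compos. Math. 140 (2004).
\bibitem[LZ]{LZ} C. Li, W. Zhang, \emph{Kudla--Rapoport cycles and derivatives of local densities}, J. Amer. Math. Soc. 35 (2022).
\bibitem[Ma]{Ma} K. Madapusi, \emph{Derived special cycles on Shimura varieties}, arXiv:2212.12849.
\bibitem[Me]{Me} W. Messing, \emph{The crystals associated to Barsotti--Tate groups: with applications to abelian schemes}, Lecture Notes in Math. 264, Springer, 1972.
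\bibitem[RSZ]{RSZ} M. Rapoport, B. Smithling, W. Zhang, \emph{On Shimura varieties for unitary groups}, Pure Appl. Math. Q. 17 (2021).
\bibitem[Sh]{Sh} G. Shimura, \emph{Confluent hypergeometric functions on tube domains}, Math. Ann. 260 (1982).
\bibitem[Te]{Te} U. Terstiege, \emph{Antispecial cycles on the Drinfeld upper half plane and degenerate Hirzebruch--Zagier cycles}, Manuscripta Math. 125 (2008).
\bibitem[TX]{TX} Y. Tian, L. Xiao, \emph{On Goren--Oort stratification for quaternionic Shimura varieties}, Compos. Math. 152 (2016).
\bibitem[Vi]{Vi} A. Vistoli, \emph{Intersection theory on algebraic stacks and on their moduli spaces}, Invent. Math. 97 (1989).
\bibitem[We]{We} A. Weil, \emph{Sur la formule de Siegel dans la th\'eorie des groupes classiques}, Acta Math. 113 (1965).
\end{thebibliography}

\end{document}
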